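\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\def\Z{{\bf Z}} \def\Q{{\bf Q}} \def\so{{\mathcal O}}
\def\Ainf{{\bf A}_{\rm inf}} \def\Acr{{\bf A}_{\rm cr}} \def\B{{\bf B}}
\def\R{{\rm R}} \def\rg{{\rm R}\Gamma} \def\LL{{\mathbb L}}
\def\AO{{\rm A}\Omega} \def\dR{{\rm dR}} \def\crr{{\rm cr}} \def\hk{{\rm HK}}
\def\et{\text{\rm\'et}} \def\proet{\text{\rm pro\'et}} \def\syn{{\rm syn}}
\def\sz{{\mathcal Z}} \def\se{{\mathcal E}} \def\sff{{\mathcal F}}
\def\sg{{\mathcal G}} \def\sh{{\mathcal H}} \def\sx{{\mathfrak X}}
\def\gm{{\mathfrak m}} \def\gq{{\mathfrak q}} \def\gn{{\mathfrak n}}
\def\phi{\varphi}
\DeclareMathOperator{\dlog}{dlog} \DeclareMathOperator{\Tot}{Tot}
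\DeclareMathOperator{\Tr}{Tr} \DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa} \DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\Rlim}{Rlim}

\begin{document}
\title{An integral basic comparison theorem for $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version with $\Z_p$-coefficients of the basic comparison theorem of Colmez and Nizio{\l}. It has no denominators and holds for every rigid analytic variety $X$ over any complete algebraically closed extension of $\Q_p$, with no assumption of smoothness, of quasi-compactness, or on formal models. In degrees $\leq r$, and in all degrees if $r\geq\dim X$, the \'etale cohomology of $\Z_p(r)$ is a filtered Frobenius eigenspace of a deformation to $\Ainf$ of the logarithmic de Rham cohomology of $\so_X^+$. Inverting $p$ locally gives back the comparison for pro-\'etale cohomology. Inverting it globally gives a comparison for the \'etale $\Q_p$-cohomology of varieties that are not quasi-compact.
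\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $C$ be a complete algebraically closed extension of $\Q_p$, with ring of integers $\so_C$, maximal ideal $\gm$, and residue field $k$. Let $\Ainf$, $\Acr$ be Fontaine's rings, and let $\xi=([\varepsilon]-1)/([\varepsilon^{1/p}]-1)$ be the usual generator of the kernel of $\Ainf\to\so_C$.

Suppose for a moment that $C=\widehat{\overline K}$, with $K$ discretely valued with perfect residue field. For a smooth rigid analytic variety $X$ over $C$ and $r\geq0$, Colmez and Nizio{\l} \cite[Th.\,1.1]{CN2} construct a quasi-isomorphism
\begin{equation}\label{CN}
\tau_{\leq r}\rg_{\proet}(X,\Q_p(r))\simeq\tau_{\leq r}\big[[\rg_{\hk}(X)\widehat\otimes\B^+_{\rm st}]^{N=0,\phi=p^r}\to\rg_{\dR}(X/\B^+_{\dR})/F^r\big].
\end{equation}
The two terms on the right are $[\rg_{\crr}(X)]^{\phi=p^r}$ and $\rg_{\crr}(X)/F^r$, where $\rg_{\crr}(X)$ is rational absolute crystalline cohomology \cite[\S5.1]{CN2}. Bosco \cite{Bos} has since proved a variant for singular varieties, as well as a formula in all degrees after inverting $t$. Hauck \cite{Ha} has introduced coefficients in the partially proper case.

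These results are all rational. They do not see torsion, and for $X$ not quasi-compact they do not compute \'etale cohomology, which calls for a theory with universal denominators (see \cite[\S2.2.3]{CN3}). The integral comparisons between syntomic and \'etale cohomology are attached to an integral model: see \cite{Ts}, \cite{CN1}, \cite{Gi} for semistable models (with denominators), and \cite[Th.\,10.1]{BMS}, \cite{BM2}, \cite{Bou} for smooth and $F$-smooth ones (without). The proof of \eqref{CN} passes from models to varieties by \'etale descent. This cannot be done integrally: \'etale locally every unit is a $p$-th power, so no differential form of positive degree survives modulo $p$. In this paper we work instead with the sheaf $\so_X^+$ in the analytic topology.

\subsection{Main results}
\subsubsection{The integral comparison theorem}
Let $X$ be any rigid analytic variety over $C$. Let $\Omega_X^{\bullet,+}$ be the logarithmic de Rham complex of $(\so_X^+,\so_X^+\cap\so_X^\times)$ over $\so_C$, and set
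$$\rg^+_{\dR}(X):=\Rlim_n\rg(X,\Omega_X^{\bullet,+}/p^n).$$
We define a functorial complex $\rg_{\Ainf}(X)$ of $\Ainf$-modules whose reduction modulo $\xi$ is $\rg^+_{\dR}(X)$. It carries a Nygaard filtration $N^\bullet$ and divided Frobenius maps $\phi_r$. Put
$$\rg_{\syn}(X,\Z_p(r)):=\big[N^r\rg_{\Ainf}(X)\xrightarrow{\ \phi_r-1\ }\rg_{\Ainf}(X)\big].$$

\begin{theorem}[Integral basic comparison theorem]\label{A}
Let $X$ be a rigid analytic variety over $C$ and let $r\geq0$. There is a natural period morphism
$$\alpha_r:\rg_{\syn}(X,\Z_p(r))\to\rg_{\et}(X,\Z_p(r)).$$
Both $\alpha_r$ and its reductions modulo $p^n$ are bijective on $H^i$ for $i\leq r$ and injective on $H^{r+1}$. They are quasi-isomorphisms if $r\geq\dim X$.
\end{theorem}

Neither bound can be improved (Remark~\ref{sharp}).

\subsubsection{The crystalline form}
Extending scalars to $\Acr$ and to $W(k)$, at the level of sheaves, gives integral crystalline and Hyodo-Kato cohomologies $\rg^+_{\crr}(X)$ and $\rg^+_{\hk}(X)$. Both have a Frobenius, and the first has a Hodge filtration $F^\bullet$.

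\begin{theorem}\label{B}
For $r\geq0$ there is an integer $c$, depending only on $p$ and $r$, such that for every rigid analytic variety $X$ over $C$ there is a natural morphism
$$\rg_{\syn}(X,\Z_p(r))\to\big[[\rg^+_{\crr}(X)]^{\phi=p^r}\to\rg^+_{\crr}(X)/F^r\big]$$
whose cone is killed by $p^c$. In particular,
$$\tau_{\leq r}\rg_{\et}(X,\Q_p(r))\simeq\tau_{\leq r}\big[[\rg^+_{\crr}(X)_\Q]^{\phi=p^r}\to\rg^+_{\crr}(X)_\Q/F^r\big].$$
\end{theorem}

\subsubsection{Relation with the rational theory}
The next theorem says that our complexes are integral forms of those in \eqref{CN}.

\begin{theorem}\label{C}
Let $C=\widehat{\overline K}$, and let $X$ be smooth, separated and quasi-compact over $C$. There are natural quasi-isomorphisms, compatible with Frobenius and Hodge filtrations,
\begin{gather*}
\rg^+_{\crr}(X)_\Q\simeq\rg_{\crr}(X),\quad \rg^+_{\hk}(X)_\Q\simeq\rg_{\hk,\breve F}(X),\quad \rg^+_{\dR}(X)_\Q\simeq\rg_{\dR}(X),\\
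\rg_{\syn}(X,\Z_p(r))_\Q\simeq\rg_{\syn}(X,\Q_p(r)),
\end{gather*}
where the right-hand sides are the complexes defined in \cite{CN2}.
\end{theorem}

Thus, inverting $p$ in Theorem~\ref{A} on each quasi-compact open of a smooth $X$ and passing to the limit, we get a quasi-isomorphism \eqref{CN}.

\begin{remark}
We disregard the locally convex topologies of \cite{CN2}, and we do not compare $\alpha_r$ with the Fontaine-Messing period map. We construct no integral monodromy operator: the passage from $\rg_{\crr}(X)$ to $\rg_{\hk}(X)\widehat\otimes\B^+_{\rm st}$ remains the rational theorem of \cite{CN2}. We also do not prove that $\rg_{\Ainf}(X)$ is perfect when $X$ is proper.
\end{remark}

\subsection{Proof of Theorems~\ref{A}, \ref{B} and~\ref{C}}
(i) \emph{The period morphism.} Modulo $p^n$, the stalks of $\so_X^+$ come from valuation rings. Without log-structure, the syntomic cohomology of such a ring is known by work of Bouis \cite{Bou} and Bhatt-Mathew \cite{BM2}; in degree $r$ it contains only the symbols of units. We encode the log-structure in a graded algebra of roots. This is a form of the infinite root stack approach to logarithmic prismatic cohomology, due to Bhatt-Mathew (as reported in \cite{KY}) and Binda-Lundemo-Merici-Park \cite{BLMP}. The grading reduces the obstruction in degree $r$ to a valuation ring with $p$-divisible value group, where it vanishes by the norm residue theorem. Theorem~\ref{B} then follows from \cite{AMMN}.

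(ii) \emph{Comparison with \cite{CN2}.} We need two facts. The first is that our de Rham-type cohomologies can be computed on a semistable model when there is one. Fibering in annuli, we reduce it to a computation on the projective line over a valuation ring, done with residues and traces in the manner of Bass-Tate \cite{BT}. For functions on polydiscs this goes back to Bartenwerfer and van der Put \cite{Ba}, \cite{vdP}. Lattices in the cohomology of the structure sheaf were obtained along these lines by Merici-R\"ulling-Saito \cite{MRS}. The modules $\Omega^{i,+}$ were studied by Gabber-Ramero \cite{GR}, Temkin \cite{Te2} and H\"ubner \cite{Hub}. Elmanto-Morrow \cite{EM} make a related use of the projective line over valuation rings.

The second fact is \'etale descent after inverting $p$. We deduce it from the theorem of Morel and Cisinski-D\'eglise \cite{CD} on rational motivic spectra.

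\medskip
\noindent\emph{Structure of the paper.} Section~2 contains the valuation theory. In Section~3 we define the integral cohomologies and compute them on semistable models. Theorems~\ref{A} and~\ref{B} are proved in Section~4, and Theorem~\ref{C} in Section~5.

\subsubsection*{Notation and conventions}
We work in derived $\infty$-categories. Brackets $[A\to B]$ denote the fiber, quotients of complexes are derived, $A_\Q:=A\otimes\Q$, and $\widehat R$ is the $p$-adic completion of $R$. We set $\rg_{\et}(X,\Z_p(r)):=\Rlim_n\rg_{\et}(X,\mu_{p^n}^{\otimes r})$ and $\rg_{\et}(X,\Q_p(r)):=\rg_{\et}(X,\Z_p(r))_\Q$.

A rigid analytic variety is a quasi-separated adic space locally of finite type over $\Spa(C,\so_C)$. Sheaves are taken for the analytic topology unless we say otherwise. We write $\Gen(y)$ for the set of generizations of a point $y$. If $f$ is a quasi-compact and quasi-separated map of locally spectral spaces, then $(\R f_*\sff)_y=\rg(f^{-1}\Gen(y),\sff)$. For the maps used below, $\R f_*$ has locally finite cohomological dimension, so it commutes with colimits and with tensoring by a constant complex.

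\section{Differential forms on valuation rings}
This section is purely algebraic. Proposition~\ref{roots} is used throughout the paper, and Proposition~\ref{line} is the computation behind Theorem~\ref{C}.

\subsection{Preliminaries}\label{prel}
A \emph{valued field} will be a pair $(L,V)$, where $L$ is an extension of $C$ and $V\supset\so_C$ is a valuation ring with fraction field $L$. We write $v:L^\times\to\Gamma$ for the valuation and $M_V:=V\setminus\{0\}$. We say that $V$ is \emph{$p$-adic} if $p\notin V^\times$ and $L=V[\frac1p]$. Let
$$\Omega^{i,+}_V\subset\Omega^i_{L/C}$$
be the $V$-module generated by the forms $\dlog g_1\wedge\dots\wedge\dlog g_i$, $g_j\in L^\times$, and let $\omega^i(V):=\Omega_V^{i,+}/p$.

We use Gabber's logarithmic cotangent complex \cite[\S8]{Ol}, \cite[\S\S6--7]{Bh1}. It is transitive, depends only on the associated log-structures, is the usual cotangent complex for strict maps, and has the logarithmic differentials as $H^0$. We also need the following two standard computations.

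(a) If $P\to Q$ is an injective integral map of integral monoids, the cotangent complex of $(R,P)\to(R',Q)$, $R':=R\otimes_{\Z[P]}\Z[Q]$, is $R'\otimes^{\rm L}_\Z(Q^{\rm gp}/P^{\rm gp})$.

(b) A log-structure generated by a uniquely $p$-divisible monoid does not change the cotangent complex modulo $p$. This applies to $(\so_C,M_{\so_C})$, because $\so_C^\times$ and $v(C^\times)$ are divisible.

We write $\LL_{(R,M)}$ for the cotangent complex over $(\so_C,M_{\so_C})$, and $\LL_V:=\LL_{(V,M_V)}$.

A $p$-torsion-free $\so_C$-algebra $R$ is \emph{$p$-Cartier smooth} if $L_{R/\so_C}/p$ is a flat $R/p$-module in degree $0$ and the inverse Cartier maps of $R/p$ over $\so_C/p$ are bijective. By a theorem of Bouis \cite[Th.\,3.1]{Bou}, which builds on results of Gabber and Gabber-Ramero, \emph{every $p$-adic $V$ is $p$-Cartier smooth}.

\subsection{The algebra of roots}
Let $(L,V)$ be $p$-adic, let $G:=\Gamma[\frac1p]$, and set
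$$S:=\bigoplus_{\gamma\in G}\{f\in L:\ v(f)\geq\gamma\}\,u^\gamma\subset L[G].$$
This is a flat graded $V$-algebra with $S_0=V$. The grading is a coaction $S\to S[G]$, and it gives a cosimplicial $V$-algebra $S^\bullet$ with $S^m=S[G^m]$. Since a diagonalizable group has no higher cohomology,
\begin{equation}\label{res}
N\to N\otimes_VS^\bullet\quad\text{is a resolution, for every $V$-module $N$.}
\end{equation}

The ring $S^m$ is graded by $G^{m+1}$. Let $M^m$ be its monoid of nonzero homogeneous elements. Let $w$ be the Gauss valuation
$$w\Big(\sum_{\gamma\in G,\,\delta\in G^m}f_{\gamma,\delta}\,u^\gamma[\delta]\Big):=\min\big(v(f_{\gamma,\delta})-\gamma\big),$$
and let $\gq$ be the prime ideal $\{w>0\}$. Homogeneous elements outside $\gq$ are units, so
\begin{equation}\label{homog}
\text{every proper homogeneous ideal of $S^m$ is contained in $\gq$.}
\end{equation}
A nonzero $s\in S^m$ is the product of $u^{-w(s)}$ and an element of $S^m\setminus\gq$. Hence $S^m_\gq$ is a $p$-adic valuation ring with value group $G$, faithfully flat over $V$.

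\begin{proposition}\label{roots}
Let $(L,V)$ be a $p$-adic valued field.
\begin{enumerate}
\item The maps $L_{S^m/\so_C}\to\LL_{(S^m,M^m)}\leftarrow S^m\otimes_V\LL_V$ are quasi-isomorphisms modulo $p$.
\item $L_{V/\so_C}$ and $\LL_V$ are flat modules in degree $0$, and $\bigwedge^i\LL_V=\Omega^{i,+}_V$. The quotient $\Omega^{i,+}_V/\Omega^i_{V/\so_C}$ is killed by $\gm$.
\item The algebras $S^m$ are $p$-Cartier smooth.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The monoid $M^m$ is the product of its group of units and of the uniquely $p$-divisible monoid $\{u^{-\gamma}:\gamma\geq0\}$, so (b) applies to the first map. For the second, $M_V\to M^m$ is integral, as each graded piece of $M^m$ is a filtered union of free $M_V$-sets of rank one. Moreover $S^m=V\otimes_{\Z[M_V]}\Z[M^m]$, and $(M^m)^{\rm gp}/L^\times=G^{m+1}$ is uniquely $p$-divisible. So (a) applies.

(2) By (1) and Bouis' theorem for $S_\gq$, the complex $S_\gq\otimes_V\LL_V/p$ is concentrated in degree $0$. Hence so is $\LL_V/p$. Since $\LL_V[\frac1p]=\Omega^1_{L/C}$, it follows that $\LL_V$ is a submodule of $\Omega^1_{L/C}$ placed in degree $0$. It is therefore flat and equal to $\Omega^{1,+}_V$, and its exterior powers are the $\Omega^{i,+}_V$. The same argument applies to $L_{V/\so_C}$.

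Let $g\in L^\times$ and $0\neq a\in\gm$. As $v(C^\times)$ is dense in the archimedean quotient of $\Gamma$, there is $b\in C^\times$ with $0\leq v(g/b)\leq v(a)$. Then $a\dlog g=(ab/g)\,d(g/b)\in\Omega^1_{V/\so_C}$. Since $\gm^2=\gm$, this proves the last claim.

(3) Flatness follows from (1) and (2). The Frobenius twist of $S^m/p$ is the graded ring $S^m/p^{1/p}$. The inverse Cartier map is linear over it, multiplies degrees by $p$, and commutes with localization. Its kernel and cokernel are therefore graded $S^m$-modules, and they vanish at $\gq$ by Bouis' theorem. By \eqref{homog}, applied to annihilators of homogeneous elements, they are zero.
\end{proof}

\begin{remark}\label{bc}
For $p$-adic $V\subset V'$ we have $\omega^i(V')=V'\otimes_V\omega^i(V)$ in two cases. The first, which is clear, is when $V'$ is a localization of $V$. The second, by (2) and transitivity, is when the value groups are equal and $V/p\to V'/p$ is ind-\'etale. In particular, $\omega^i$ does not change when a valued field is replaced by a dense subfield.
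\end{remark}

\subsection{Traces}
In this subsection valued fields need not be $p$-adic.

\begin{proposition}\label{trace}
Let $(L,V)$ be a valued field and $L'/L$ a finite extension. If $\eta\in\Omega^i_{L'/C}$ lies in $\Omega^{i,+}_W$ for every extension $W$ of $V$ to $L'$, then $\Tr_{L'/L}\eta\in\Omega^{i,+}_V$.
\end{proposition}

\begin{proof}
The case $i=0$ is clear, so let $i\geq1$.

\smallskip\noindent$\bullet$ \emph{Reduction to degree $p$.} Let $(L^t,V^t)$ be the maximal tame extension of a strict henselization. We claim that $\Omega^{1,+}_{V^t}=V^t\cdot\Omega^{1,+}_V$. The analogous claim is clear for the strict henselization, which is ind-\'etale and has the same value group. The remaining steps are extensions generated by an element $x$ whose valuation is not in the previous value group, with $x^\ell$ in the previous field and $\ell$ a prime invertible in $V$. The new valuation ring is additively generated by the monomials $cx^j$ that it contains, and each nonzero element is a unit times a monomial. Since $\dlog x=\ell^{-1}\dlog x^\ell$, the claim follows.

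By faithful flatness, $\Omega^{i,+}_{V^t}\cap\Omega^i_{L/C}=\Omega^{i,+}_V$. Traces commute with base change, so we may assume $L=L^t$. The absolute Galois group of $L$ is then a pro-$p$ group, and $L'/L$ is a tower of extensions of degree $p$. It thus suffices to treat the case where $V$ is henselian, the absolute Galois group of $L$ is pro-$p$, and $L'=L(x)$ has degree $p$.

\smallskip\noindent$\bullet$ \emph{Reduction to $i=1$.} Polynomials of degree $<p$ split over $L$, so $L'^\times$ is generated by $L^\times$ and the elements $x-a$, $a\in L$. If $a\neq b$ and $v(x-b)\geq v(x-a)$, then
$$\dlog(x-a)=\frac{x-b}{x-a}\dlog(x-b)+\frac{b-a}{x-a}\dlog(b-a),$$
and both coefficients are in $W$. So any finite subset of $\Omega_W^{1,+}$ lies in $W\Omega_V^{1,+}+W\dlog(x-b)$ for a single $b$. Hence $\Omega^{i,+}_W$ is additively generated by forms $\eta'\wedge f\dlog g$, with $\eta'\in\Omega_V^{i-1,+}$, $f\in W$, $g\in L'^\times$. It remains to show that $\Tr(f\dlog g)\in\Omega^{1,+}_V$.

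\smallskip\noindent$\bullet$ \emph{The case $i=1$.} As $f$ is integral over $V$, there is a basis of $L'/L$ in which the matrix $A$ of $f$ has entries in $V$. Let $B$ be the matrix of $g$. Diagonalizing $A$ and $B$ simultaneously over $\overline L$, we find $\Tr(f\dlog g)=\tr(AB^{-1}dB)$: the two terms involving the differential of the change of basis cancel. Write $B=U_1DU_2$ with $U_1,U_2\in{\rm GL}_p(V)$ and $D$ diagonal. Using $BAB^{-1}=A$, we get
$$\tr(AB^{-1}dB)=\tr(A\,dU_1\,U_1^{-1})+\tr(U_2AU_2^{-1}\,D^{-1}dD)+\tr(AU_2^{-1}dU_2).$$
Each term lies in $\Omega^{1,+}_V$.
\end{proof}

\subsection{Discs and annuli over a valuation ring}\label{annuli}
Let $(L,V)$ be $p$-adic. Let $\sz$ be the Riemann-Zariski space of the valuation rings $W$ of $L(T)$ that contain $V$, and let $\so$ be its structure sheaf, with stalks $W$. The space $\sz$ is the limit of the integral projective $V$-models of $L(T)$ dominating ${\bf P}^1_V$. The cohomology of a vector bundle pulled back from a model is the colimit of its cohomologies on the models. Since the fibers of a model have dimension $1$, it vanishes in degrees $\geq2$.

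\begin{lemma}\label{gg}
Let $\se$ be an $\so$-submodule of a constant sheaf of $L(T)$-vector spaces. If $\se$ is generated by its global sections, then $H^a(\sz,\se)=0$ for $a>0$.
\end{lemma}

\begin{proof}
First let $\se=\so$. We have $H^0(\sz,\so)=V$ and $H^1(\sz,\so)[\frac1p]=H^1({\bf P}^1_L,\so)=0$. So $H^1(\sz,\so)=0$ if and only if $H^0(\sz,\so/p)=V/p$.

If $L$ is algebraically closed, semistable models are cofinal by the stable modification theorem \cite{Te1}. Their fibers are connected reduced curves of arithmetic genus $0$, so they have $H^1(\so)=0$, as wanted.

In general, extend $V$ to a valuation ring $\overline V$ of $\overline L$ and let $\overline\sz$ be the corresponding space. The map $\overline\sz\to\sz$ is surjective, because all extensions to $\overline L$ of a valuation of $L$ are conjugate. It is faithfully flat on stalks. Hence $H^0(\sz,\so/p)\subset H^0(\overline\sz,\so/p)=\overline V/p$. The stalk of $\so/p$ at the point $\{f:f(0)\in V\}$ is $V/p$, so $H^0(\sz,\so/p)=V/p$.

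For general $\se$, we may pass to a filtered union and assume that $\se$ is generated by $m$ sections. They define an $L(T)$-point of a Grassmannian, which extends to some model. This gives an exact sequence $0\to\mathcal K\to\so^m\to\se\to0$ of vector bundles pulled back from a model. We conclude because $H^1(\sz,\so)=0$ and $H^2(\sz,\mathcal K)=0$.
\end{proof}

Let $(B,\delta)$ be either $(V[T],dT)$ or $(V[T,\pi/T],\dlog T)$, with $\pi\in M_V$. Set
$$\Omega^{i,+}_B:=B\otimes_V\big(\Omega_V^{i,+}\oplus\Omega_V^{i-1,+}\wedge\delta\big),\qquad \sz_B:=\{W\in\sz:\ W\supset B\}.$$
For $W\in\sz_B$, the ring $W[\frac1p]$ is either $L(T)$ or the local ring $\so_P$ of a closed point $P$ of $\Spec B[\frac1p]$. Let $\overline W$ be the image of $W$ in the residue field of $W[\frac1p]$.

Fix such a $P$. The integral closure $V_P$ of $V$ in $L(P)$ is a Pr\"ufer domain, hence so is $B_P:=B\cdot V_P\subset L(P)$. The map $W\mapsto\overline W$ identifies the closed subset $\{W\subset\so_P\}$ of $\sz_B$ with $\Spec B_P$. Let $N_P^i\subset\Omega^i_{L(P)/C}$ be the $V_P$-module generated by the products of $\dlog$'s. The quasi-coherent sheaf $\sg_P^i$ on $\Spec B_P$ attached to $B\cdot N^i_P$ has stalks $\Omega^{i,+}_{\overline W}$.

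Let $\sg^i$ be the subsheaf of the constant sheaf $\Omega^i_{L(T)/C}$ on $\sz$ with stalks $\Omega_W^{i,+}$. Taking residues gives a surjection, and we define $\sff^i$ by the exact sequence on $\sz_B$
\begin{equation}\label{residue}
0\to\sff^i\to\sg^i\xrightarrow{\ \rm Res\ }\bigoplus_P\sg_P^{i-1}\to0.
\end{equation}

\begin{proposition}\label{line}
\begin{enumerate}
\item The stalk $\sff^i_W$ is generated over $W$ by the products of $\dlog$'s of units of $W[\frac1p]$, and $\sff_W^i/p=\omega^i(\overline W)$.
\item $\rg(\sz_B,\sff^i)=\Omega_B^{i,+}$, in degree $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume $W[\frac1p]=\so_P$, with maximal ideal $\gn=(z)\subset W$. Let $E^i$ be the module generated as in the statement. Let $J^i=\gn\,\Omega^i_{\so_P/C}+dz\wedge\Omega^{i-1}_{\so_P/C}$ be the kernel of $\Omega^i_{\so_P/C}\to\Omega^i_{L(P)/C}$. We have $J^i\subset E^i$, because $\gn\,\Omega^i_{\so_P/C}\subset E^i$ and
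$$h\,dz=(1+hz)\dlog(1+hz)-z\,dh,\qquad h\in\so_P.$$
So $E^i/J^i=\Omega^{i,+}_{\overline W}$. As $J^i$ is a $\Q$-vector space, $E^i/p=\omega^i(\overline W)$.

An element of $\Omega_W^{i,+}$ can be written $a+b\wedge\dlog z$ with $a\in E^i$, $b\in E^{i-1}$. Its residue vanishes exactly when $b\in J^{i-1}$, and then $b\wedge\dlog z\in J^i$. Hence $\sff^i_W=E^i$.

(2) Let $j:\sz_B\to\sz$ be the inclusion. We have $\Gen(W)\cap\sz_B=\Gen(W[B])$, so $\R j_*j^*\sg^i=B\cdot\sg^i$. This sheaf is generated by its global sections. By Lemma~\ref{gg}, $\sg^i$ is acyclic on $\sz_B$. The sheaves $\sg_P^{i-1}$ are acyclic too.

Next we show that ${\rm Res}$ is surjective on global sections. It is $B$-linear, so it suffices to lift an element $\eta\in N_P^{i-1}$. Let $\theta\in L(P)$ be the image of $T$, and put
$$\widetilde\eta:=\Tr_{L(P)(T)/L(T)}\big(\eta\wedge\dlog(T-\theta)\big).$$
Every valuation ring of $L(P)(T)$ that contains $V$ also contains $V_P$. So $\widetilde\eta\in H^0(\sz,\sg^i)$ by Proposition~\ref{trace}. Over $\overline L$ we have $\widetilde\eta=\sum_\sigma\sigma(\eta)\wedge\dlog(T-\sigma\theta)$. Thus its residue is $\eta$ at $P$ and $0$ at the other closed points of $\Spec B[\frac1p]$. By \eqref{residue}, $\sff^i$ is acyclic.

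Clearly $\Omega^{i,+}_B\subset H^0(\sz_B,\sff^i)$. Conversely, a global section of $\sff^i$ has no pole on $\Spec B[\frac1p]$, so it is a finite sum $\sum_nT^n(a_n+b_n\wedge\delta)$ with $a_n\in\Omega^i_{L/C}$ and $b_n\in\Omega^{i-1}_{L/C}$. Let $W$ be the Gauss valuation ring for the variable $T$. Every element of $L(T)^\times$ is a constant times a quotient of primitive polynomials, so
$$\Omega_W^{i,+}=W\otimes_V(\Omega_V^{i,+}\oplus\Omega_V^{i-1,+}\wedge\delta).$$
Hence $a_n\in\Omega_V^{i,+}$ and $b_n\in\Omega_V^{i-1,+}$ for all $n$. This finishes the case of the disc. For the annulus, the Gauss valuation for the variable $\pi/T$ shows in addition that $\pi^na_n$ and $\pi^nb_n$ lie in these modules. So the section is in $\Omega^{i,+}_B$.
\end{proof}

\section{Integral cohomologies}
We now apply prismatic cohomology to the algebra of roots of $\so_X^+$, and compare the result with the cohomology of a semistable model.

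\subsection{Review of prismatic cohomology}\label{review}
Let $R$ be a $p$-torsion-free $\so_C$-algebra. Let $\AO(R):=\phi^*\Delta_{\widehat R/\Ainf}$ be its Frobenius-twisted derived prismatic cohomology for the prism $(\Ainf,(\xi))$. It has a Nygaard filtration $N^\bullet$ and semilinear maps $\phi_j=\phi/\phi(\xi)^j:N^j\to\AO$. Our choice of $\xi$ trivializes the Breuil-Kisin twists, and the syntomic complex of \cite{BMS} becomes
$$\Z_p(r)(R)=\big[N^r\AO(R)\xrightarrow{\phi_r-1}\AO(R)\big].$$
Let $\dR(R)$ be the $p$-completed derived de Rham complex of $R$ over $\Z$, with its Frobenius and Hodge filtration $F^\bullet$. Set
$${\rm FM}_r(R):=[F^r\dR(R)\xrightarrow{\phi-p^r}\dR(R)],\qquad T_r(R):=\rg_{\et}(\Spec\widehat R[\tfrac1p],\Z_p(r)).$$
We use the following known results.

\smallskip
(P1) $\AO(R)/\phi(\xi)$ has a multiplicative exhaustive increasing filtration ${\rm Fil}_\bullet$, whose graded pieces are the $p$-completions of $\bigwedge^jL_{R/\so_C}[-j]$. The map $\phi_j$ identifies $N^j/N^{j+1}$ with ${\rm Fil}_j$ (\cite[\S7, \S15]{BS}, \cite[\S5.1]{BL}).

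(P2) $\AO(R)/\xi$ is the $p$-completed derived de Rham complex of $R/\so_C$, and $\AO(R)\widehat\otimes^{\rm L}\Acr\simeq\dR(R)$ (\cite[\S5.2]{BL}, \cite[\S3]{LL}).

(P3) $T_0(R)/p\simeq\big[(\AO(R)/p)[\frac1\xi]\big]^{\phi=1}$ \cite[Th.\,9.1]{BS}. There is a natural map $\gamma_r:\Z_p(r)\to T_r$, compatible with symbols \cite[\S8.3]{BL}. We put $E_r:={\rm Cone}(\gamma_r)/p$.

(P4) Let $R$ be $p$-Cartier smooth, hence $F$-smooth. Then $E_r(R)$ is the cohomology of a complex of \'etale sheaves $\se_r$ on $\Spec R$, which is supported on $p=0$ and has $\sh^j(\se_r)=0$ for $j<r$. At a point with strict henselization $R'$, the stalk of $\sh^r(\se_r)$ is the quotient of $H^r_{\et}(R'[\frac1p],\mu_p^{\otimes r})$ by the subgroup generated by the symbols of units of $R'$. See \cite[Th.\,1.8, \S4]{BM2}, together with \cite[\S8.4]{BL} and \cite[Th.\,G]{AMMN}.

(P5) On $p$-torsion-free quasisyntomic rings there is a natural map $\beta_r:\Z_p(r)\to{\rm FM}_r$ that becomes a quasi-isomorphism after inverting $p$ \cite[Th.\,F, Th.\,6.17, Th.\,6.22]{AMMN}. Both functors are quasisyntomic sheaves and are $p$-completely left Kan extended from polynomial rings \cite[\S5]{AMMN}.

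(P6) The functors $N^j/(p^n,\xi^n)$, $F^j\dR/p^n$, $\Z_p(r)/p^n$ and $T_r/p^n$ commute with filtered colimits. For the last one this is the Gabber-Fujiwara theorem \cite[\S6]{BM1}.

\begin{lemma}\label{isog}
The map $\beta_r$ extends to all rings. Its cone is killed, as a functor, by a power $p^c$ depending only on $p$ and $r$.
\end{lemma}

\begin{proof}
Let $Q$ be the cone. By descent and left Kan extension, it suffices to consider its restriction to $p$-torsion-free quasiregular semiperfectoid algebras over a fixed perfectoid quasisyntomic cover $R_0$ of $\Z_p$. There $Q$ is concentrated in degrees $[-1,1]$. So it is enough to show that each $H^jQ(R)$ is killed by a power of $p$ independent of $R$.

Suppose that $p^n$ does not kill $H^jQ(R_n)$, for $n\geq1$. The completed colimit $R$ of the rings $R_1\times\dots\times R_n\times R_0$ is again such an algebra, and each $R_n$ is a direct factor of it. Then $H^jQ(R)$ is derived $p$-complete and $p$-power torsion, with unbounded exponent. This is impossible by \cite{Bh2}.
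\end{proof}

Write $D:=\AO/p$, and keep the notation $N^j$ for $N^j/p$. Modulo $p$ we have $\phi(\xi)=\xi^p$. Let $m\geq2r+2$. On $\xi^mD$ the map $\phi_r-1$ is $\xi^mx\mapsto\xi^m(\xi^{(p-1)m-pr}\phi(x)-x)$. It is a quasi-isomorphism, since $D$ is derived $\xi$-complete and the map is $-1$ on the $\xi$-adic graded pieces. Hence
\begin{equation}\label{trunc}
\Z_p(r)/p\simeq\big[N^r/\xi^mD\xrightarrow{\phi_r-1}D/\xi^mD\big].
\end{equation}

\subsection{Definition of the integral cohomologies}\label{defs}
Let $X$ be a rigid analytic variety and $M:=\so^+_X\cap\so_X^\times$. For $x\in X$, let $(L_x,V_x)$ be the residue field with its valuation ring; it is $p$-adic. The kernel of $\so^+_{X,x}\to V_x$ is a $\Q$-vector space. So $(\so^+_{X,x},M_x)\to(V_x,M_{V_x})$ is strict and bijective modulo $p^n$. Consequently $\omega_X^i:=\Omega_X^{i,+}/p$ has stalks $\omega^i(V_x)$.

Let $G_X:=(\so_X^\times/\so_X^{+,\times})[\frac1p]$. The condition $v_x(f)\geq\gamma$ is open in $x$. So there is a sheaf of graded subrings $S_X\subset\so_X[G_X]$ with stalks $\bigoplus_\gamma\{f\in\so_{X,x}:v_x(f)\geq\gamma\}u^\gamma$. It gives a cosimplicial $\so_X^+$-algebra $S_X^\bullet$, functorial in $X$, with the pre-log structure $M^\bullet$ formed by the monomials with coefficient in $\so_X^\times$. Modulo $p^n$, its stalk at $x$ is the algebra $S^\bullet$ attached to $V_x$.

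Let $F$ be one of the functors in (P6). For a $p$-adic $V$, and for $X$ as above, set
$$F^{\log}(V):=\Tot F(S^\bullet),\qquad F_X:=\Tot_m\big(U\mapsto F(S_X^m(U))\big)^a,$$
where $(-)^a$ denotes sheafification. By Proposition~\ref{roots}, (P1) and (P2), the complexes $F(S^m)$ are bounded below uniformly in $m$ and $V$. So the totalization commutes with stalks, and
\begin{equation}\label{stalk}
(F_X)_x=F^{\log}(V_x).
\end{equation}
We define
\begin{align*}
N^r\rg_{\Ainf}(X)&:=\Rlim_n\rg\big(X,(N^r/(p^n,\xi^n))_X\big),\\
F^r\rg^+_{\crr}(X)&:=\Rlim_n\rg\big(X,(F^r\dR/p^n)_X\big),\\
\rg^+_{\hk}(X)&:=\Rlim_n\rg\big(X,(\dR/p^n)_X\otimes^{\rm L}_{\Acr/p^n}W_n(k)\big),
\end{align*}
the case $r=0$ giving $\rg_{\Ainf}(X)$ and $\rg^+_{\crr}(X)$. The proof of \eqref{trunc} also applies to the derived $\xi$-complete complex $\rg_{\Ainf}(X)/p$. Hence
\begin{equation}\label{synsheaf}
\rg_{\syn}(X,\Z_p(r))\simeq\Rlim_n\rg\big(X,(\Z_p(r)/p^n)_X\big).
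\end{equation}

Let $\dR(R,M)$ be the logarithmic derived de Rham complex over $\Z$ of a pre-log ring \cite[\S\S6--7]{Bh1}. Modulo $p$, its Hodge filtration and its (exhaustive) conjugate filtration both have graded pieces $\bigwedge^i\LL_{(R,M)/\Z}[-i]/p$. Since $L_{\so_C/\Z}/p\simeq\so_C/p[1]$, for an algebra over $(\so_C,M_{\so_C})$ we have:
\begin{equation}\label{devis}
\text{these graded pieces are finite extensions of the }\textstyle\bigwedge^j\LL_{(R,M)}[-j]/p,\quad j\leq i.
\end{equation}

\begin{proposition}\label{sheaves}
Let $X$ be a rigid analytic variety.
\begin{enumerate}
\item The cohomology algebras of $(\AO/(p,\phi(\xi)))_X$ and $(\dR/p)_X$ are $\omega_X^*$ and $\omega^*_X\otimes_{\so_C/p,\phi}\Acr/p$.
\item $(\AO/(p^n,\xi))_X\simeq\Omega^{\bullet,+}_X/p^n$. Hence $\rg_{\Ainf}(X)/\xi\simeq\rg^+_{\dR}(X)$.
\item $(\dR/p^n)_X\simeq\dR(\so_X^+,M)/p^n$, compatibly with $\phi$ and $F^\bullet$.
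\end{enumerate}
\end{proposition}

\begin{proof}
We check the statements on stalks. By (P1) and Proposition~\ref{roots}, $H^j(\AO(S^m)/(p,\phi(\xi)))=S^m\otimes_V\omega^j(V)$. Claim (1) follows from \eqref{res} and (P2), as $\Acr/p$ is free over $\Ainf/(p,\phi(\xi))$.

For (3), consider the maps
$$\dR(\so_X^+,M)/p^n\to\Tot\dR(S_X^\bullet,M^\bullet)/p^n\leftarrow\Tot\dR(S_X^\bullet)/p^n.$$
By Proposition~\ref{roots} and \eqref{res}, their analogs for the exterior powers of the cotangent complexes over $\so_C$ are quasi-isomorphisms. We conclude by \eqref{devis}: all the pieces lie in degrees $\geq0$, so the union of the conjugate filtration commutes with $\Tot$.

The same zig-zag for ordinary de Rham complexes over $\so_C$ gives (2). Indeed, $S^m$ is $p$-Cartier smooth, so its derived and ordinary de Rham complexes over $\so_C$ agree modulo $p^n$.
\end{proof}

\subsection{Local-global compatibility}

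\begin{proposition}\label{relative}
Let $Y$ be a rigid analytic variety. Let $f:X\to Y$ be the relative disc $\{|T|\leq1\}$, or the relative annulus $\{|\pi|\leq|T|\leq1\}$ with $\pi\in M(Y)$. Let $(B,\delta)$ be $(\so_Y^+[T],dT)$ or $(\so_Y^+[T,\pi/T],\dlog T)$, respectively. Then
$$B\otimes_{\so_Y^+}(\omega_Y^i\oplus\omega_Y^{i-1}\wedge\delta)\xrightarrow{\ \sim\ }\R f_*\omega_X^i.$$
\end{proposition}

\begin{proof}
Fix $y\in Y$ and use the notation of \S\ref{annuli} for $V=V_y$. The space $Z:=f^{-1}\Gen(y)$ is $\Spa(B[\frac1p],B)$. The map $W\mapsto\overline W$ identifies the closed subset $\{W:p\notin W^\times\}$ of $\sz_B$ with $Z$. This subset contains the support of $\sff^i/p$, so by Proposition~\ref{line}(2) it suffices to show that $\omega^i_X|_Z=\sff^i/p$.

If $x\in Z$ corresponds to $W$, then ${\rm Frac}(\overline W)$ is dense in $L_x$. So the two sheaves have the same stalks, by Remark~\ref{bc} and Proposition~\ref{line}(1). Both are therefore subsheaves of $U\mapsto\prod_{x\in U}\omega^i(V_x)$. In both cases the sections are, locally, the sums of forms $h\dlog g_1\wedge\dots\wedge\dlog g_i$, with $|h|\leq1$ and $g_j$ invertible. For $\omega^i_X$ the functions are analytic. For $\sff^i/p$ they are rational in $T$, with coefficients that we may lift from $L_y$ to $\so_{Y,y}$. Such a form depends only on $h$ modulo $p\so^+$ and on the $g_j$ modulo $1+p\so^+$. Since rational functions are locally dense, the two subsheaves coincide.
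\end{proof}

A formal $\so_C$-scheme $\sx$ is \emph{semistable} if it is Zariski locally \'etale over
$$\Spf\so_C\{T_0,\dots,T_s,T_{s+1}^{\pm1},\dots,T_d^{\pm1}\}/(T_0\cdots T_s-\pi),\qquad\pi\in\so_C\setminus\{0\}.$$
We give it the log-structure $M_\sx:=\so_\sx\cap\so_\sx[\frac1p]^\times$, and write $\Omega^i_\sx$ for its logarithmic differentials over $\so_C$.

\begin{proposition}[Local-global compatibility]\label{locglob}
Let $\sx$ be semistable, with generic fiber $X$ and specialization map ${\rm sp}:X\to\sx$.
\begin{enumerate}
\item $\Omega^i_\sx/p^n\xrightarrow{\sim}\R\,{\rm sp}_*(\Omega_X^{i,+}/p^n)$.
\item Naturally in $\sx$, and compatibly with $\phi$ and $F^\bullet$, the complexes $\rg^+_{\dR}(X)$, $\rg^+_{\crr}(X)$, $\rg^+_{\hk}(X)$ are, respectively, the logarithmic de Rham cohomology of $\sx$, its absolute log-crystalline cohomology, and the log-crystalline cohomology of its special fiber over $W(k)$.
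\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may take $n=1$. It suffices to compute $\rg(X,\omega_X^i)$ when $\sx=\Spf R'$ is \'etale over a standard model $\Spf R$ as above. Let $X_0$ be the generic fiber of $\Spf R$. It is an iterated relative annulus:
$$|\pi/(T_0\cdots T_{j-1})|\leq|T_j|\leq1\quad(0\leq j<s),\qquad |T_j|=1\quad(j>s).$$
At each step $B$ is a free $\so^+_Y$-module. So Proposition~\ref{relative} gives, by induction, $\rg(X_0,\omega^i)=\Omega^i_R/p$.

Let $g:X\to X_0$ be the given map and let $x\in X_0$. The ring $R'/p\otimes_{R/p}V_x/p$ is the reduction of an \'etale $V_x$-algebra, and the local rings of such an algebra are valuation rings. Hence $g^{-1}\Gen(x)$ is the spectrum of $R'/p\otimes_{R/p}V_x/p$. By Remark~\ref{bc}, the restriction of $\omega_X^i$ to it is the quasi-coherent sheaf attached to $R'/p\otimes_{R/p}\omega^i(V_x)$. Therefore $\R g_*\omega^i_X=R'/p\otimes_{R/p}\omega_{X_0}^i$. As $R'/p$ is flat over $R/p$, we get $\rg(X,\omega_X^i)=\Omega^i_{R'}/p$.

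(2) The de Rham case is immediate from (1). By (1) and \eqref{devis}, the map
$$\dR(\so_\sx,M_\sx)/p^n\to\R\,{\rm sp}_*\dR(\so_X^+,M)/p^n$$
is a filtered quasi-isomorphism. Its source is the absolute log-crystalline complex of $\sx$ with its Hodge filtration (\cite[Th.\,7.22]{Bh1}, \cite[\S1.9]{Be}). So the crystalline case follows from Proposition~\ref{sheaves}(3). The last case follows from it by crystalline base change along $\Acr/p^n\to W_n(k)$.
\end{proof}

\section{The period morphism}
We first prove the comparison for a valuation ring and then globalize it.

\subsection{Local period morphism}
Let $(L,V)$ be $p$-adic. The complex $T_r(V)/p$ is the Galois cohomology of $\widehat L:=\widehat V[\frac1p]$ with coefficients in $\mu_p^{\otimes r}$.

\begin{lemma}\label{generic}
The map $T_r(V)/p\to(T_r/p)^{\log}(V)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We may assume $r=0$. Let $Q$ be the cone of $D(V)\to\Tot D(S^\bullet)$; it is derived $\xi$-complete. By (P1), the cohomology groups of $Q/\xi^p$ are extensions of kernels and cokernels of the maps $\Omega^j_{V/\so_C}/p\to\omega^j(V)$. By Proposition~\ref{roots}(2), they are killed by the maximal ideal of $\so_C^\flat$. This ideal is idempotent, so it also kills the cohomology of each $Q/\xi^{pn}$, and of their limit $Q$. Hence $Q[\frac1\xi]=0$.

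The complexes $D(S^m)$ lie in degrees $\geq0$, so inverting $\xi$ commutes with $\Tot$. The lemma now follows from (P3).
\end{proof}

By this lemma, $E_r^{\log}(V):=\Tot E_r(S^\bullet)$ is the cone of a map $(\Z_p(r)/p)^{\log}(V)\to\rg(\widehat L,\mu_p^{\otimes r})$.

\begin{proposition}\label{local}
The complex $E_r^{\log}(V)$ lies in degrees $\geq r+1$. It is zero if the $p$-cohomological dimension of $\widehat L$ is at most $r$.
\end{proposition}

\begin{proof}
$\bullet$ \emph{The first claim.} By Proposition~\ref{roots}(3) and (P4), each $E_r(S^m)$ lies in degrees $\geq r$. Hence so does $E_r^{\log}(V)$, and
$$H^rE_r^{\log}(V)={\rm Eq}\big(H^rE_r(S)\rightrightarrows H^rE_r(S[G])\big),\qquad H^rE_r(S)=H^0(\Spec S,\sh^r\se_r).$$
Suppose that $s$ is a nonzero element of this equalizer. Its support in $\Spec S$ is defined by a proper radical ideal $I$, which contains $p$ and therefore $\gm S$.

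A character $\chi:G\to\so_C^\times$ gives an evaluation map $S[G]\to S$. Its composites with the two cofaces are the identity and the automorphism $fu^\gamma\mapsto\chi(\gamma)fu^\gamma$. So this automorphism fixes $s$ and preserves $I$. The reductions $G\to k^\times$ of such characters separate the elements of $G$, since $G$ is torsion-free and $\so_C^\times$ is divisible. By linear independence of characters, $I$ is homogeneous. By \eqref{homog}, $\gq$ lies in the support of $s$.

On the other hand, let $W$ be the strict henselization of $S_\gq$. It is a valuation ring with $p$-divisible value group $G$, and $W[\frac1p]$ is its fraction field. So every nonzero element of $W[\frac1p]$ is a unit of $W$ times a $p$-th power. By the norm residue theorem \cite{Vo}, $H^r(W[\frac1p],\mu_p^{\otimes r})$ is generated by symbols, hence by symbols of units. By (P4), the stalk of $\sh^r\se_r$ at $\gq$ is zero. This is a contradiction.

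\smallskip\noindent$\bullet$ \emph{The second claim.} By the first claim and the long exact sequence, it suffices to show that $(\Z_p(r)/p)^{\log}(V)$ lies in degrees $\leq r+1$. Use \eqref{trunc}, and put $\overline N{}^j:=\Tot(N^j/\xi^mD)(S^\bullet)$ for $j\leq r+1$. By (P1) and \eqref{res}, the cone of $\overline N{}^{j+1}\to\overline N{}^j$ lies in degrees $\leq j$.

Let $i\geq r+1$. Then $H^i(\overline N{}^r)\to H:=H^i(\overline N{}^0)$ is bijective, so $\phi_r$ is a semilinear endomorphism of $H$. Moreover $H^i(\overline N{}^{r+1})\to H^i(\overline N{}^r)$ is surjective, and $\phi_r=\xi^p\phi_{r+1}$ on $\overline N{}^{r+1}$. Hence $\phi_r(H)\subset\xi H$. As $H$ is killed by a power of $\xi$, the map $\phi_r$ is nilpotent, and $\phi_r-1$ is bijective on $H$. This holds for all $i\geq r+1$, which proves the claim.
\end{proof}

\subsection{Proof of Theorems~\ref{A} and~\ref{B}}
Replacing $X$ by $X_{\rm red}$ changes none of the complexes involved, so we may assume that $X$ is reduced. Let $\epsilon$ be the projection from the \'etale site of $X$ to its analytic site. For an affinoid $U$ we have $T_r(\so^+(U))/p^n=\rg_{\et}(U,\mu_{p^n}^{\otimes r})$ \cite[\S3.2]{Hu}. The sheafification of this presheaf is $\R\epsilon_*\mu_{p^n}^{\otimes r}$, with stalks $T_r(V_x)/p^n$. We thus have maps
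$$(\Z_p(r)/p^n)_X\xrightarrow{\ \gamma_r\ }(T_r/p^n)_X\xleftarrow{\ \sim\ }\R\epsilon_*\mu_{p^n}^{\otimes r}.$$
The second one is induced by $\so_X^+\to S_X^\bullet$, and it is a quasi-isomorphism by \eqref{stalk} and Lemma~\ref{generic}. We define $\alpha_r$ by applying $\Rlim_n\rg(X,-)$ and using \eqref{synsheaf}.

For $n=1$, the cone of $\gamma_r$ has stalks $E_r^{\log}(V_x)$, so it lies in degrees $\geq r+1$ by Proposition~\ref{local}. This bound is preserved by extensions, by $\rg(X,-)$ and by $\Rlim$. The field $\widehat L_x$ has a dense subfield of transcendence degree $\leq\dim X$ over $C$, so its cohomological dimension is at most $\dim X$ \cite[Th.\,2.5.1]{Ber}. Hence the cone is zero if $r\geq\dim X$. This proves Theorem~\ref{A}.

For Theorem~\ref{B}, apply $\Rlim_n\rg(X,(-/p^n)_X)$ to the map $\beta_r$. We get a map from $\rg_{\syn}(X,\Z_p(r))$ to
$$[F^r\rg^+_{\crr}(X)\xrightarrow{\phi-p^r}\rg^+_{\crr}(X)]\simeq\big[[\rg^+_{\crr}(X)]^{\phi=p^r}\to\rg^+_{\crr}(X)/F^r\big].$$
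By Lemma~\ref{isog}, $p^c$ kills the cone of $\beta_r$ as a functor, so it kills the cone of this map. \qed

\begin{remark}\label{sharp}
Let $X$ be the torus $\{|T_1|=\dots=|T_d|=1\}$ with $d>r$. Then $\alpha_r/p$ is not surjective on $H^{r+1}$. Indeed, let $V$ be the valuation ring at the Gauss point, and let $W$ be the strict henselization of $S_\gq$. Classes in the image vanish over $W[\frac1p]$, because $(\Z_p(r)/p)(W)$ lies in degrees $\leq r$ \cite[Th.\,G]{AMMN}. The twist of the symbol $\{T_1,\dots,T_{r+1}\}$ does not vanish there. To see this, note that $H^{r+1}((\Z_p(r+1)/p)(W))$ injects into Galois cohomology by (P4), and that the symbol maps to $\dlog T_1\wedge\dots\wedge\dlog T_{r+1}\neq0$ in the differentials of the residue field of $W$.
\end{remark}

\section{Comparison with the rational theory}
It remains to prove Theorem~\ref{C}. In view of Proposition~\ref{locglob}, the point is that our cohomologies satisfy \'etale descent after inverting $p$.

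\subsection{Homotopy invariance and excision}
We write $E(X)=\Rlim_n\rg(X,\mathcal A_n)$ for any of the three theories given by the sheaves of algebras
$$\mathcal A_n=\bigoplus_i(\Omega_X^{i,+}/p^n)[-i],\qquad(\dR/p^n)_X,\qquad(\dR/p^n)_X\otimes^{\rm L}_{\Acr/p^n}W_n(k).$$
By Proposition~\ref{sheaves}(1), $\sh^*(\mathcal A_1)=\omega_X^*\otimes_{\so_C/p}\Lambda$, where $\Lambda$ is $\so_C/p$, $\Acr/p$ or $k$, respectively. The sheaves $\omega^i_X$ are flat over $\so_C/p$, so Proposition~\ref{relative} also applies to the sheaves $\sh^i(\mathcal A_1)$.

\begin{proposition}\label{axioms}
Let $X$ be a rigid analytic variety.
\begin{enumerate}
\item $E(X)\xrightarrow{\sim}E(X\times{\bf A}^1)$, where ${\bf A}^1$ is the analytic affine line.
\item There is a class $h\in H^2E({\bf P}^1)$ such that $(1,h):E(X)\oplus E(X)[-2]\xrightarrow{\sim}E(X\times{\bf P}^1)$.
\item Let $g:X'\to X$ be \'etale, and an isomorphism over a closed subvariety $Z\subset X$. Then $[E(X)\to E(X\setminus Z)]\xrightarrow{\sim}[E(X')\to E(X'\setminus Z)]$.
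\end{enumerate}
\end{proposition}

\begin{proof}
All complexes are derived $p$-complete, so quasi-isomorphisms can be checked with $\mathcal A_1$.

(1) The affine line is the union of the discs $\{|p^mT|\leq1\}$. Let $f_m$ be the projection to $X$ from its product with the $m$-th disc. By Proposition~\ref{relative}, the cohomology sheaves of ${\rm Cone}(\mathcal A_1\to\R f_{m*}\mathcal A_1)$ are generated over $\sh^*(\mathcal A_1)$ by the $(p^mT)^{j+1}$ and the $(p^mT)^jd(p^mT)$, $j\geq0$. These sections restrict to $0$ modulo $p$ on the previous disc. So the hypercohomology groups of these cones form pro-zero systems, and (1) follows.

(2) Let $q:X\times{\bf P}^1\to X$ be the projection. Cover ${\bf P}^1$ by two discs meeting in the unit circle. By Proposition~\ref{relative},
$$\R q_*\sh^i(\mathcal A_1)=\sh^i(\mathcal A_1)\oplus\sh^{i-1}(\mathcal A_1)[-1],$$
where the second summand is given by multiplication by the \v{C}ech class of $\dlog T$. For $X$ a point, this shows that $H^2({\bf P}^1,\mathcal A_1)$ is free over $\Lambda$ on this class, and that $H^3({\bf P}^1,\mathcal A_1)=0$. So the class lifts to some $h\in H^2E({\bf P}^1)$. For general $X$, the multiplicative spectral sequence $\R^aq_*\sh^i(\mathcal A_1)\Rightarrow\R^{a+i}q_*\mathcal A_1$ has two columns. It shows that $(1,h):\mathcal A_1\oplus\mathcal A_1[-2]\to\R q_*\mathcal A_1$ is a quasi-isomorphism.

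(3) An \'etale map is locally an open immersion followed by a finite \'etale map, and the local rings of $X$ are henselian. Since $g$ preserves the residue fields at the points of $Z$, it is a local isomorphism at these points. So the local cohomology complexes of $\mathcal A_1$ along $Z$ are the same on $X$ and on $X'$.
\end{proof}

\subsection{\'Etale descent}

\begin{proposition}\label{descent}
On smooth quasi-compact varieties, the presheaves $F^r\rg^+_{\crr}(-)_\Q$, $\rg^+_{\hk}(-)_\Q$ and $F^r\rg^+_{\dR}(-)_\Q$, $r\geq0$, satisfy \'etale hyperdescent.
\end{proposition}

\begin{proof}
It suffices to treat the three presheaves $E_\Q$. Indeed, $\rg^+_{\crr}/F^r$ and $\rg^+_{\dR}/F^r$ are finite extensions of direct summands of the first theory, and $F^r\rg^+_{\dR}$ lies in degrees $\geq r$.

Let $A$ be a smooth affinoid $C$-algebra. For a smooth $A$-scheme $Y$ of finite type, let $Y^{\rm an}$ be its analytification over $\Spa A$. By Proposition~\ref{axioms}(1) and (3), the presheaf $Y\mapsto E(Y^{\rm an})$ is ${\bf A}^1$-invariant and satisfies Nisnevich descent. By (2), its shifts by $2j$, $j\geq0$, form an $\Omega$-spectrum with respect to ${\bf P}^1$. So it is represented by an object of the stable motivic homotopy category ${\rm SH}(A)$. Suspension spectra of smooth schemes of finite type are compact, so the rationalization of this object represents $Y\mapsto E(Y^{\rm an})_\Q$.

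The ring $A$ is noetherian of finite dimension and contains a square root of $-1$. Therefore every rational object of ${\rm SH}(A)$ is a Beilinson motive, and satisfies \'etale descent \cite[Cor.\,16.2.14, Th.\,14.3.4]{CD}. In particular, $E_\Q$ satisfies descent for finite \'etale covers of smooth affinoids.

It also satisfies descent for finite open covers, because $E$ does and these involve only finite limits. These two kinds of covers generate the \'etale topology \cite[Prop.\,8.2.20]{KL}. Finally, a sheaf with values in complexes in degrees $\geq0$ satisfies hyperdescent.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Quasi-compact semistable formal schemes form a base of the \'etale site of smooth varieties over $C=\widehat{\overline K}$, and restriction to this base is an equivalence on hypersheaves \cite[\S3.1.2]{CN2}. The complexes $F^r\rg_{\crr}(X)$ and $\rg_{\hk,\breve F}(X)$ are defined in \cite[\S3.2.2, \S4.1.1]{CN2} by hypersheafifying the corresponding rational cohomologies of the models. Filtered de Rham cohomology is obtained in the same way \cite[\S3.2.1]{CN2}.

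By Proposition~\ref{locglob}, these presheaves on models are the restrictions of $F^r\rg^+_{\crr}(-)_\Q$, $\rg^+_{\hk}(-)_\Q$ and $F^r\rg^+_{\dR}(-)_\Q$. By Proposition~\ref{descent}, the latter are already hypersheaves. This gives the first three quasi-isomorphisms. Finally, $\rg_{\syn}(X,\Q_p(r))=[F^r\rg_{\crr}(X)\xrightarrow{\phi-p^r}\rg_{\crr}(X)]$ by \cite[\S5.1]{CN2}, so the fourth follows from the first and Theorem~\ref{B}. \qed

\end{document}
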